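\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Lem}[thm]{Lemma}
\newtheorem{Cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Dfn}[thm]{Definition}
\newtheorem{Ex}[thm]{Example}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theequation}{e\,\arabic{section}.\arabic{equation}}

\newcommand{\af}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\ep}{\varepsilon}
\newcommand{\dt}{\delta}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\id}{{\rm id}}

\title{Rokhlin towers without remainder for automorphisms on simple nuclear $C^*$-algebras}
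\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a unital separable simple nuclear $C^*$-algebra. We show that every automorphism of $A$ with the tracial (cyclic) Rokhlin property has the (cyclic) Rokhlin property. If $A$ is stably finite and approximately divisible, then an automorphism has the Rokhlin property if and only if it is strongly outer. No condition is placed on the traces or on the induced maps on $K$-theory. In particular, every automorphism of the scaled ordered $K$-theory of a unital simple $A\T$-algebra of real rank zero is induced by an automorphism with the Rokhlin property. Nuclearity cannot be omitted from the first result, and approximate divisibility is necessary for the second.
\end{abstract}

\section{Introduction}

Connes proved that every aperiodic automorphism of the hyperfinite ${\rm II}_1$ factor admits central Rokhlin towers \cite{Con}. For a $C^*$-algebra, the Rokhlin property asks for two approximately central towers of projections, of heights $n$ and $n+1$, whose sum is exactly the identity. Kishimoto derived it from strong outerness for UHF-algebras \cite{K1}, and for approximately inner automorphisms of simple $A\T$-algebras of real rank zero with a unique trace \cite{K2}. Matui \cite[Section 4]{M} treated simple AH-algebras of real rank zero and slow dimension growth, assuming that there are finitely many extremal traces and that a power of the automorphism is approximately inner. The case of Kirchberg algebras is due to Nakamura \cite{N}. The tracial Rokhlin property \cite{OP} and its cyclic form \cite{LO1} allow a small remainder, and they have been much easier to verify.

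Let $A$ be a unital simple $A\T$-algebra of real rank zero. Lin and Osaka \cite[Theorem 3.5]{LO2} showed that every automorphism of $K_1(A)$ is induced by an automorphism which is trivial on $K_0(A)$ and has the tracial cyclic Rokhlin property. Phillips \cite{P} showed that the tracial Rokhlin property is generic on $\cZ$-stable algebras of tracial rank zero. He obtained the same for the Rokhlin property when the algebra absorbs ${\mathcal O}_\infty$ or a UHF-algebra of infinite type. Strong outerness is known to imply the tracial Rokhlin property for algebras of tracial rank zero with finitely many extremal traces \cite{M,MS2}. It also implies finite Rokhlin dimension \cite{HWZ}, where the towers consist of positive elements, under restrictions on the trace simplex \cite{Li,W}. Very recently, equivariant $\cZ$-stability was established for arbitrary trace simplices \cite{OAI,G1}, and Gardella \cite{G2} classified strongly outer actions and showed that they absorb the Bernoulli shift on $\cZ$. The question considered here is when the towers can be made of projections with no remainder at all.

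We show that the remainder can always be removed. On every unital separable simple nuclear $C^*$-algebra, the tracial Rokhlin property implies the Rokhlin property, and the same holds for the cyclic versions (Theorem \ref{MT1}). This needs no assumption on real rank, comparison, $K$-theory or the UCT, and it fails without nuclearity (Example \ref{Exnonnuc}). We then show that, on a stably finite approximately divisible algebra in this class, \emph{every} strongly outer automorphism has the Rokhlin property (Theorem \ref{MT2}). This removes both of Matui's hypotheses. As far as we know, it is new even for AF-algebras with a unique trace. Among $\cZ$-stable algebras, the approximately divisible ones are exactly those for which the conclusion holds (Theorem \ref{MT3}). For the problem of Lin and Osaka, it follows that the maps on $K_0$ and $K_1$ can both be prescribed, with no remainder. In the case that they consider, the towers are also cyclic (Corollary \ref{Creal}). For a general map on $K_0$, cyclic towers need not exist (Example \ref{Excyc}).

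The earlier proofs use the hypothesis on $K$-theory to make the floors of a tower equivalent in the central sequence algebra, and thereby to make the remainder invariant. In general neither is possible. We instead perturb the automorphism by a central unitary which turns the remainder into the base of a new tower. We then show that this unitary is a coboundary, so that the perturbation can be undone. Several familiar ideas enter. The remainder is moved by the excision argument of Matui and Sato \cite{MS}. The use of a shift on the compact operators goes back to Kishimoto \cite{K1}, and the use of coboundaries to Connes and to Herman and Ocneanu \cite{HO}. Lemma \ref{Lmodel} is an elementary instance of stable uniqueness, in the spirit of \cite{DE,GS}.

\section{Preliminaries}

We fix the following notation.

\medskip
(1) Throughout, $A$ is a unital separable simple infinite dimensional $C^*$-algebra and $\af\in\Aut(A)$. We write $T(A)$ for the tracial state space and $\rho_A:K_0(A)\to {\rm Aff}(T(A))$ for the pairing. Cuntz subequivalence is denoted by $\precsim$. We use two standard facts. Every nonzero hereditary subalgebra of $A$ contains arbitrarily many mutually orthogonal nonzero positive elements. Any finitely many nonzero positive elements of $A$ Cuntz dominate a common nonzero positive element.

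\medskip
(2) An element $x$ is \emph{$(\cG,\dt)$-central} if $\|[x,g]\|<\dt$ for all $g\in\cG$.

\medskip
(3) Fix a free ultrafilter $\omega$. Let $A_\omega$ be the norm ultrapower and put $F=A_\omega\cap A'$. If $T(A)\ne\emptyset$, a \emph{limit trace} is one of the form $(a_m)\mapsto\lim_\omega\tau_m(a_m)$ with $\tau_m\in T(A)$. Let $A^\omega$ be the quotient of $A_\omega$ by the common kernel ideal of the limit traces, and put $\bar F=A^\omega\cap A'$. The map $F\to\bar F$ is surjective, and every countable subset of its kernel $J$ has a positive contraction in $J$ acting as a unit on it \cite[Section 4]{KR}. All the induced automorphisms are again denoted by $\af$.

\medskip
(4) We use the \emph{$\ep$-test} \cite[Lemma 3.1]{KR} in the following form. Consider countably many $*$-polynomial equations, with coefficients in $A_\omega$, in finitely many unknown contractions and their translates under $\af$. If every finite subsystem has approximate solutions in $A_\omega$, then the system has a solution. Commutation with $A$ can be included among the equations. The same holds in $A^\omega$, with errors measured in the uniform $2$-norm.

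\medskip
(5) A projection $e\in F$ is a \emph{tower of height $n$} if its \emph{floors} $e,\af(e),\dots,\af^{n-1}(e)$ are mutually orthogonal. The tower is \emph{cyclic} if $\af^n(e)=e$. Recall that projections whose sum is $1$ are automatically orthogonal.

\medskip
(6) The algebra $A$ is \emph{approximately divisible} \cite{BKR} if there is a unital homomorphism $M_2\oplus M_3\to F$. Taking commuting copies, one then gets a unital homomorphism $M_k\oplus M_{k+1}\to F$ for every $k$. Such algebras absorb the Jiang--Su algebra $\cZ$ \cite{TW2}. Unital simple AH-algebras with slow dimension growth and real rank zero, and in particular simple $A\T$-algebras of real rank zero, are approximately divisible \cite{EGL}.

\begin{Dfn}[\cite{OP,LO1}]\label{Dtr}
The automorphism $\af$ has the \emph{tracial Rokhlin property} if, for every $n\ge1$, finite $\cF\subset A$, $\ep>0$ and $a\in A_+\setminus\{0\}$, there are mutually orthogonal nonzero $(\cF,\ep)$-central projections $e_0,\dots,e_{n-1}\in A$ such that
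$$
\|\af(e_i)-e_{i+1}\|<\ep\quad(0\le i\le n-2)\qquad{\rm and}\qquad 1-\sum_{i=0}^{n-1}e_i\precsim a.
$$
If one can also arrange $\|\af(e_{n-1})-e_0\|<\ep$, then $\af$ has the \emph{tracial cyclic Rokhlin property}.
\end{Dfn}

\begin{Dfn}\label{Drok}
The automorphism $\af$ has the \emph{Rokhlin property} if, for every $n\ge1$, there are towers $e,f\in F$ of heights $n$ and $n+1$ such that
$$
\sum_{i=0}^{n-1}\af^i(e)+\sum_{j=0}^{n}\af^j(f)=1.
$$
If both towers can be taken cyclic, then $\af$ has the \emph{cyclic Rokhlin property}.
\end{Dfn}

\begin{Dfn}
Suppose that $T(A)\neq\emptyset$. The automorphism $\af$ is \emph{strongly outer} if, for every $k\ne0$ and every $\af^k$-invariant $\tau\in T(A)$, the extension of $\af^k$ to $\pi_\tau(A)''$ is outer.
\end{Dfn}

\begin{Remark}
When $A$ is finite, the word ``nonzero'' may be dropped from Definition \ref{Dtr}. Definition \ref{Drok} is the usual Rokhlin property, that is, Rokhlin dimension zero in the sense of \cite{HWZ}. One of the two towers may be zero. Some authors use the name for the cyclic version.
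\end{Remark}

The next three results are needed only in Section 4.

\begin{thm}[{\cite{OAI}; \cite[Theorem B]{G1}}]\label{TMcD}
Suppose that $A$ is nuclear and $\cZ$-stable with $T(A)\neq\emptyset$. For every $\af\in\Aut(A)$ and every $k$, there is a unital homomorphism from $M_k$ into the fixed point algebra $\bar F^\af$.
\end{thm}

\begin{thm}[{\cite[Section 4]{CETWW}, extending \cite[Theorem 4.1]{BBSTWW}}]\label{Tcomp}
Suppose that $A$ is nuclear and $\cZ$-stable with $T(A)\neq\emptyset$. Then $T(F)$ is the closed convex hull of the traces $x\mapsto\tau(ax)/\tau(a)$, where $\tau$ is a limit trace and $a\in A_+\setminus\{0\}$. Moreover, if $x,y\in F_+$ and $d_\sigma(x)<d_\sigma(y)$ for all $\sigma\in T(F)$, then $x\precsim y$ in $F$. Here $d_\sigma(x)=\lim_k\sigma(x^{1/k})$.
\end{thm}

\begin{thm}[{\cite[Section 4]{Ln}}]\label{TLin}
Let $A$ be an AH-algebra with slow dimension growth and real rank zero, and let $\af$ have the tracial Rokhlin property. Suppose that, for some $k\ge1$, the map $\af_{*0}^k$ is the identity on a subgroup $G$ with $\rho_A(G)$ dense in $\rho_A(K_0(A))$. Then $\af$ has the tracial cyclic Rokhlin property.
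\end{thm}

\section{Automorphisms on simple nuclear $C^*$-algebras}

In this section $A$ is nuclear. Our goal is Theorem \ref{MT1}.

The first lemma follows the proof of property (SI) in \cite{MS}. The difference is that $p$ is only required to be nonzero, and the size of $c$ is chosen after $p$.

\begin{Lem}\label{Lexc}
For every finite $\cF\subset A$ and $\ep>0$ there are a finite set $\cG\subset A$ and $\dt>0$ with the following property. For each nonzero $(\cG,\dt)$-central projection $p\in A$ there is $y\in A_+\setminus\{0\}$ such that, for every $(\cG,\dt)$-central positive contraction $c\precsim y$, there is an $(\cF,\ep)$-central contraction $s\in A$ with
$$
ps=s\qquad{\rm and}\qquad\|s^*s-c\|<\ep.
$$
\end{Lem}

\begin{proof}
We may assume that $\cF$ is a self-adjoint set of contractions containing $1$. Put $\cF'=\{ab:a,b\in\cF\}$. Fix a pure state $\lambda$ of $A$ and $\eta>0$. By \cite[Lemma 3.1]{MS}, there are $N$ and $d_i,b_{l,i}\in A$ ($1\le i,l\le N$) such that
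\begin{equation}\label{epure}
\Big\|a-\sum_{l,i,j}\lambda(d_i^*ad_j)\,b_{l,i}^*b_{l,j}\Big\|<\eta\qquad(a\in\cF').
\end{equation}
Let $\kappa>0$ be a number which will be taken small in terms of $\eta$, $N$ and the norms of the $d_i$ and $b_{l,i}$. By excision \cite[Proposition 2.2]{AAP}, there is a positive $x\in A$ of norm one with $\|x(z-\lambda(z))x\|<\kappa$ for all $z=d_i^*ad_j$, $a\in\cF'$.

Choose $\dt<\kappa$, and a finite set $\cG$ containing the $d_i$ and $b_{l,i}$, so that $\|pxp\|>1-\kappa$ for every nonzero $(\cG,\dt)$-central projection $p$. This is possible. Otherwise there would be a nonzero projection $p\in F$ with $\|px\|\le1-\kappa$, whereas the homomorphism $a\mapsto pa$ is isometric on the simple algebra $A$.

Given $p$, choose mutually orthogonal nonzero positive elements $y_1,\dots,y_N$ in the hereditary subalgebra generated by $(pxp-1+\kappa)_+$. Choose $y\neq0$ with $y\precsim y_l$ for all $l$. Given $c$, there are contractions $t_l\in\overline{y_lA}$ with $\|t_l^*t_l-c\|<\kappa$. Then $pt_l=t_l$, and $t_l^*t_m=0$ for $l\ne m$. Also $t_l^*(1-x)t_l\le\kappa$, so $\|xt_l-t_l\|\le\kappa^{1/2}$. Thus, for the elements $z$ above,
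$$
\|t_l^*zt_m-\dt_{lm}\lambda(z)c\|\le 2\kappa+(\kappa+4\kappa^{1/2})\|z\|.
$$
Put $s_0=\sum_{l,i}d_it_lb_{l,i}$. Recall that $c$ almost commutes with the $b_{l,i}$, and $p$ with the $d_i$. So, if $\kappa$ is small enough, (\ref{epure}) gives
$$
\|s_0^*as_0-ac\|<2\eta\quad(a\in\cF')\qquad{\rm and}\qquad\|ps_0-s_0\|<\eta.
$$
Expanding $(as_0-s_0a)^*(as_0-s_0a)$ into four terms, we get $\|[a,s_0]\|^2\le8\eta$ for $a\in\cF$. If $\eta$ is small enough, $s=ps_0/\max\{1,\|s_0\|\}$ is as required.
\end{proof}

\begin{Lem}\label{Ltwo}
Suppose that $\af$ has the tracial Rokhlin property, and let $n,N\ge1$. There are a tower $p\in F$ of height $N$, a tower $e\in F$ of height $n$ and a contraction $s\in F$ such that, with $r=1-\sum_{i=0}^{n-1}\af^i(e)$,
$$
ps=s,\qquad [\af^k(e),p]=0,\qquad s^*s\,\af^k(r)=\af^k(r)\qquad(k\in\Z).
$$
If $\af$ has the tracial cyclic Rokhlin property, both towers can be taken cyclic.
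\end{Lem}

\begin{proof}
Let $(\cF_m)$ be increasing finite sets with dense union in $A$. Let $\cG_m\supset\cF_m$ and $\dt_m<1/m$ be given by Lemma \ref{Lexc} for $\cF_m$ and $1/m$. Apply Definition \ref{Dtr} with $N$, $\cG_m$ and $\dt_m$, and let $p^{(m)}$ be the bottom projection. Let $y_m$ be the element which Lemma \ref{Lexc} associates with $p^{(m)}$. By (1) of Section 2, there is $a_m\in A_+\setminus\{0\}$ with $\bigoplus_{|k|\le m}\af^k(a_m)\precsim y_m$.

Now apply Definition \ref{Dtr} with $n$ and $a_m$, and with tolerance less than $1/m$. We obtain projections $e_i^{(m)}$ with remainder $r_m\precsim a_m$. Put
$$
b_m=\sum_{|k|\le m}\af^k(r_m),\qquad c_m=\min\{mb_m,1\}.
$$
Then $c_m\precsim y_m$, and $\|(1-c_m)\af^k(r_m)\|^2\le\|(1-c_m)^2b_m\|\le1/m$ for $|k|\le m$. We take the $e_i^{(m)}$ so central that $c_m$ is $(\cG_m,\dt_m)$-central and that $\af^k(e_i^{(m)})$ is $(\cF_m\cup\{p^{(m)}\},1/m)$-central for $|k|\le m$. Lemma \ref{Lexc}, applied to $c_m$, gives a contraction $s_m$. The sequences $(p^{(m)})$, $(e_0^{(m)})$ and $(s_m)$ define $p$, $e$ and $s$. In the cyclic case, use the cyclic form of Definition \ref{Dtr} both times.
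\end{proof}

\begin{Dfn}\label{Dabs}
Let $X\subset F$ be a self-adjoint set. A contraction $s\in F$ \emph{absorbs} $X$ if $s^*\af^k(s)=0$ for all $k\ne0$, and
$$
s^*\af^k(x)=0,\qquad s^*s\,\af^k(x)=\af^k(x)\qquad(x\in X,\ k\in\Z).
$$
In this case $s$ also absorbs the $\af$-invariant $C^*$-algebra generated by $X$.
\end{Dfn}

\begin{Lem}\label{Lcastle}
Suppose that $\af$ has the tracial Rokhlin property, and let $n\ge2$. There are towers $e,f\in F$ of heights $n$ and $n+1$, a projection $r\in F$ and a contraction $s\in F$ such that
\begin{equation}\label{ecastle}
\sum_{i=0}^{n-1}\af^i(e)+\sum_{j=0}^{n}\af^j(f)+r=1,\qquad es=s,
\end{equation}
and $s$ absorbs $\{r\}$. If $\af$ has the tracial cyclic Rokhlin property, one can take $f=0$ and $\af^n(e)=e$.
\end{Lem}

\begin{proof}
By the $\ep$-test, it suffices to fix $K\ge n^2+n$ and to obtain the relations of Definition \ref{Dabs} for $|k|\le K$. Let $N>2K+2n$ be a multiple of $n$. Let $p$, $e'$, $r'$ and $s$ be the elements given by Lemma \ref{Ltwo}. Write $p_j=\af^j(p)$ and $e_i=\af^i(e')$. Any $N$ consecutive $p_j$ are orthogonal, and they commute with the $e_i$ and with $r'$. Put
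$$
P=\sum_{|j|\le K}p_j,\qquad r=r'(1-P).
$$
We cut $1-r$ into columns, one of which begins with $p$. Define
$$
b=e_0\Big(1-\sum_{j=-K-n+1}^{K}p_j\Big),
$$
$$
x_0=(e_0+r')p_{-K},\qquad x_l=e_lp_{-K}\quad(0<l\le n-1),
$$
$$
y_{n-1}=(e_{n-1}+r')p_K,\qquad y_l=e_lp_K\quad(0\le l<n-1).
$$
Consider the following columns of projections:

(i) $\af^m(p)$, $0\le m<n$;

(ii) $\af^m(b)$, $0\le m<n$;

(iii) $\af^m(x_l)$, $-l\le m<K$, one column for each $0\le l<n$;

(iv) $\af^m(y_l)$, $n-K\le m<n-l$, one column for each $0\le l<n$.

\noindent
We have $\sum_lx_l=p_{-K}$ and $\sum_ly_l=p_K$. So the terms of (i), those of (iii) with $m\ge0$ and those of (iv) with $m\le0$ add up to $P$. The terms of (iii) with $m<0$ are the $e_ip_j$ with $0\le i<n$ and $-K-n+1+i\le j<-K$. The terms of (iv) with $m>0$ are the $e_ip_j$ with $0\le i<n$ and $K<j\le K+i$. For a fixed $i$, these terms and $\af^i(b)$ add up to $e_i(1-P)$. Hence the sum of all the projections in (i)--(iv) is
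$$
P+(1-r')(1-P)=1-r.
$$

The columns in (iii) and (iv) have height at least $n^2$. Each of them can therefore be cut into consecutive blocks of heights $n$ and $n+1$. Let $e$ be the sum of the bottom projections of all blocks of height $n$, including (i) and (ii). Let $f$ be the corresponding sum for height $n+1$. Since $p\le e$, (\ref{ecastle}) holds.

In the cyclic case we define $e$ and $r$ differently. The projection $Q=\sum_{j=0}^{N-1}p_j$ is $\af$-invariant, and we put
$$
e=\sum_{0\le j<N,\ n\mid j}p_j+(1-Q)e',\qquad f=0,\qquad r=(1-Q)r'.
$$
Then $\af^n(e)=e$, and (\ref{ecastle}) holds again.

In both cases $r\le r'$, and $p_jr=0$ for $|j|\le K$. The first fact gives $s^*s\af^k(r)=\af^k(r)$. Since $s=ps$, the second gives $s^*\af^k(r)=0$ for $|k|\le K$. Finally, $pp_k=0$ gives $s^*\af^k(s)=0$ for $0<|k|\le K$.
\end{proof}

Let $H$ be the Hilbert space with orthonormal basis $\{\dt_*\}\cup\{\dt_k:k\in\Z\}$. Let $\cK$ be the algebra of compact operators on $H$, with matrix units $E_{ij}$. Let $V$ be the unitary with $V\dt_*=\dt_*$ and $V\dt_k=\dt_{k+1}$.

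\begin{Lem}\label{Lmodel}
Let $C$ be any $C^*$-algebra with an automorphism $\af$, and let $\bt=\af\otimes\Ad V$ on $C\otimes\cK$. Let $h\in C$ be self-adjoint and put $w=\exp(ih\otimes E_{**})$. For every $\ep>0$ there is a unitary $z\in1+C\otimes\cK$ such that
$$
\|w-z\bt(z)^*\|<\ep.
$$
\end{Lem}

\begin{proof}
The group ${\mathcal U}$ of unitaries in $1+C\otimes\cK$ acts isometrically on itself by $z\cdot u=zu\bt(z)^*$. Put $\eta=\ep/4$, and choose $N$ with $\|h\|/N<\eta$. Let $L$ be a large integer, to be specified. For $1\le k\le N$ put $I_k=\{(k-1)L+1,\dots,kL\}$. Let $Q\in\cK$ be the diagonal operator with entries $k/N$ on $I_k$ and $0$ elsewhere. Put $d=\exp(ih\otimes Q)$, and denote its diagonal entries by $d_k$.

We first construct a diagonal unitary $y\in{\mathcal U}$. Put $m=NL$. Let $y_*=1$, let $y_k=1$ for $k\le0$, and let $y_k=d_k\af(y_{k-1})$ for $1\le k\le m$. The unitary $y_m$ is a product of exponentials. So there are unitaries $g_0=y_m,g_1,\dots,g_l=1$ in $1+C$ with $\|g_j-g_{j-1}\|<\eta$. Put $y_{m+j}=\af^j(g_j)$ for $1\le j\le l$, and $y_k=1$ for $k>m+l$. The $k$-th entry of $y\bt(y)^*$ is $y_k\af(y_{k-1})^*$, and $y$ commutes with $w$. Therefore
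\begin{equation}\label{ediag}
\|y\cdot1-d\|<\eta\qquad{\rm and}\qquad\|y\cdot w-wd\|<\eta.
\end{equation}

Next we compare $d$ with $wd=\exp(ih\otimes(E_{**}+Q))$. Put $\xi_0=\dt_*$ and $\xi_k=L^{-1/2}\sum_{j\in I_k}\dt_j$. Then $Q\xi_k=(k/N)\xi_k$ and $\|V\xi_k-\xi_k\|\le(2/L)^{1/2}$. Let $U$ be the unitary which permutes these vectors cyclically, $\xi_0\mapsto\xi_1\mapsto\cdots\mapsto\xi_N\mapsto\xi_0$, and is the identity on their orthogonal complement. Evaluating on the $\xi_k$, we see that
\begin{equation}\label{eperm}
\|UQU^*-(E_{**}+Q)\|=1/N.
\end{equation}
Write $U=\exp(iT)$, where $T$ is self-adjoint, is supported on the span of the $\xi_k$, and has a matrix in this basis which does not depend on $L$. Choose $L$ so large that $\|VTV^*-T\|<\eta/2$.

By averaging over long intervals of $\Z$, we obtain an approximate unit $(c_\mu)$ of $C$ with $\|\af(c_\mu)-c_\mu\|\to0$. Put $v_\mu=\exp(ic_\mu\otimes T)\in{\mathcal U}$. Eventually $\|\bt(v_\mu)-v_\mu\|<\eta/2$. Also $v_\mu\to1\otimes U$ strictly, so $v_\mu dv_\mu^*\to\exp(ih\otimes UQU^*)$ in norm. By (\ref{eperm}), some $v=v_\mu$ satisfies $\|v\cdot d-wd\|<2\eta$. Together with (\ref{ediag}), this gives $\|(y^*vy)\cdot1-w\|<4\eta$.
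\end{proof}

\begin{Lem}\label{Lstab}
Let $C\subset F$ be a separable $\af$-invariant $C^*$-subalgebra which is absorbed by $s$. Put $s_*=1$ and $s_k=\af^k(s)$.

{\rm (1)} The formula $\Phi(x\otimes E_{ij})=s_ixs_j^*$ defines a homomorphism $\Phi:C\otimes\cK\to F$ with $\Phi\circ(\af\otimes\Ad V)=\af\circ\Phi$.

{\rm (2)} For every self-adjoint $h\in D=\Phi(C\otimes\cK)$ there is a unitary $z\in F$ with $\exp(ih)=z\af(z)^*$.
\end{Lem}

\begin{proof}
Definition \ref{Dabs} gives $xs_i^*s_jy=\dt_{ij}xy$ for $x,y\in C$ and $i,j\in\{*\}\cup\Z$. This proves (1).

We claim that $D$ is absorbed by some $s'\in F$. Let $K\ge1$ and $\Lambda=\{*\}\cup\{-K,\dots,K\}$. Choose integers $N_i>K$ ($i\in\Lambda$) whose mutual distances exceed $K$, and put $R=\sum_{i\in\Lambda}E_{N_i,i}$. Then $R^*R$ is the projection $1_\Lambda$ onto the span of $\{\dt_i:i\in\Lambda\}$. Moreover, $R^*1_\Lambda=0$ and $R^*V^kR=0$ for $0<|k|\le K$. For a positive contraction $c\in C$, put $t=\Phi(c\otimes R)$. Then $t^*\af^k(t)=0$ for $0<|k|\le K$. Given a finite subset of $D$, we can make $t^*x$ and $t^*tx-x$ arbitrarily small for all $x$ in it, by taking $K$ large and $c$ far out in an approximate unit. The $\ep$-test proves the claim.

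By (1), applied to $D$ and $s'$, there is an equivariant homomorphism $D\otimes\cK\to F$ which sends $h\otimes E_{**}$ to $h$. By Lemma \ref{Lmodel}, the equation $\exp(ih)=z\af(z)^*$ has approximate unitary solutions in $F$. By the $\ep$-test, it has a solution.
\end{proof}

\begin{thm}\label{MT1}
Let $A$ be a unital separable simple nuclear infinite dimensional $C^*$-algebra and let $\af\in\Aut(A)$.

{\rm (1)} If $\af$ has the tracial Rokhlin property, then it has the Rokhlin property.

{\rm (2)} If $\af$ has the tracial cyclic Rokhlin property, then it has the cyclic Rokhlin property.
\end{thm}

\begin{proof}
The case $n=1$ of Definition \ref{Drok} is trivial, so fix $n\ge2$. Let $e,f,r,s$ be as in Lemma \ref{Lcastle}. Let $C$ be generated by the $\af^k(r)$, $k\in\Z$, and let $\Phi$ and $D$ be as in Lemma \ref{Lstab}.

It suffices to find $w=\exp(ih)$, with $h=h^*\in D$, such that the automorphism $\bt=\Ad w\circ\af$ of $F$ has towers $e',f'$ of the required kind. Indeed, Lemma \ref{Lstab} gives $w=z\af(z)^*$ with $z\in F$. Then $\bt=\Ad z\circ\af\circ\Ad z^*$, and $z^*e'z$, $z^*f'z$ are the required towers for $\af$.

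(1) Put $v=s\af(r)\in D$ and $q=vv^*$. Then $v^*v=\af(r)$, $q\le e$ and $q\af(r)=0$. The symmetry
$$
w=v+v^*+1-q-\af(r)
$$
equals $\exp(i\pi g)$ for the projection $g=(1-w)/2\in D$. The floors $\af^i(e)$ ($1\le i<n$) and $\af^j(f)$ ($1\le j\le n$) are orthogonal to $q$, because $q\le e$. They are orthogonal to $\af(r)$, because the preceding floors are orthogonal to $r$. So $\Ad w$ fixes every projection below one of these floors. Also $\bt(r)=q$. With $e'=e-q$ and $f'=f+r$, we get
$$
\bt^i(e')=\af^i(e)-\af^i(q)\quad(0\le i<n),
$$
$$
\bt^j(f')=\af^j(f)+\af^{j-1}(q)\quad(1\le j\le n).
$$
By (\ref{ecastle}), these projections and $f'$ add up to $1$.

(2) Now $f=0$ and $\af^n(e)=e$, so that $\af(r)=r$. Put $q_k=\Phi(r\otimes E_{kk})$. Then $\af(q_k)=q_{k+1}$ and $q_0+q_n\le e$. The projections $r,q_0,q_n$ are the diagonal matrix units of an image of $M_3$ in $D$. Let $w$ be the unitary which acts there as the cyclic permutation
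$$
r\mapsto q_0\mapsto q_n\mapsto r,
$$
and which is $1$ on $1-r-q_0-q_n$. It is of the form $\exp(ih)$ with $h=h^*\in D$. Put $e'=e-q_0$ and $f'=r$. As before,
$$
\bt^i(e')=\af^i(e)-q_i\quad(0\le i<n),\qquad\bt^j(f')=q_{j-1}\quad(1\le j\le n).
$$
These projections and $f'$ add up to $1$. Finally,
$$
\bt^n(e')=w(e-q_n)w^*=e-q_0=e',\qquad\bt^{n+1}(f')=wq_nw^*=f'.
$$
So both towers are cyclic.
\end{proof}

\section{Strongly outer automorphisms and prescribed $K$-theory}

We now start from strong outerness. The following lemma is an instance of the local-to-global principle of Szab\'o and Wouters \cite{SW}. It can also be deduced from \cite[Corollary B]{G2} and Connes' theorem. We give a direct proof from Theorem \ref{TMcD}.

\begin{Lem}\label{Lunif}
Suppose that $A$ is nuclear and $\cZ$-stable, that $T(A)\ne\emptyset$ and that $\af$ is strongly outer. For every $n\ge2$ there are matrix units $(x_{ij})_{i,j\in\Z/n\Z}$ in $\bar F$ with $\sum_ix_{ii}=1$ and $\af(x_{ii})=x_{i+1,i+1}$.
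\end{Lem}

\begin{proof}
Fix a finite set $\cF\subset A$. For a tuple $x=(x_{ij})$ of contractions, let $\Delta(x)$ be the sum of $y^*y$ as $y$ runs over the finitely many elements
$$
x_{ij}^*-x_{ji},\quad x_{ij}x_{kl}-\dt_{jk}x_{il},\quad1-\sum_ix_{ii},\quad\af(x_{ii})-x_{i+1,i+1},\quad[x_{ij},a]\ \ (a\in\cF).
$$
Suppose that $(z_l)$ is a partition of unity by $\af$-invariant projections which commute with $A$ and with the tuples $x^{(l)}$. Then
\begin{equation}\label{eglue}
\Delta\Big(\sum_lz_lx^{(l)}\Big)=\sum_lz_l\Delta(x^{(l)}).
\end{equation}

\emph{Claim.} For each $\tau\in T(A)$, the infimum of $\tau(\Delta(x))$ over tuples in $A$ is $0$.

Replacing $\tau$ by $\frac13\sum_k2^{-|k|}\tau\circ\af^k$, we may assume that $\af$ extends to $N=\pi_\tau(A)''$. By Kaplansky's density theorem, we may use tuples in $N$. Let $\mu$ be the measure on the extreme boundary of $T(A)$ with barycenter $\tau$. The center of $N$ is $L^\infty(\mu)$, and $\tau(ga)=\int g(\sigma)\sigma(a)\,d\mu(\sigma)$ for $g\in L^\infty(\mu)$ and $a\in A$ (see \cite[Section 3.1]{Sa}). The action of $\af$ on the center comes from the map $\sigma\mapsto\sigma\circ\af$. By (\ref{eglue}), we may treat the periodic and the aperiodic points of this map separately. Let $\eta>0$.

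Let $\sigma$ be an extreme trace with an orbit of length $m$. The weak closure of $A$ for the average of the orbit is $\bigoplus_{j=0}^{m-1}\af^j(R)$, where $R$ is the hyperfinite ${\rm II}_1$ factor. By strong outerness, $\theta=\af^m|_R$ is aperiodic. Any two aperiodic automorphisms of $R$ are outer conjugate \cite{Con}. So $\theta$ is outer conjugate to $\theta\otimes\bigotimes_1^\infty\Ad u^m$, where $u\in M_n$ is the cyclic shift. Hence $R$ contains unital systems of matrix units $(y_{ik})$ which, in the $2$-norm, are as central as we wish and nearly satisfy $\theta(y_{ii})=y_{i+m,i+m}$. The tuple
$$
x_{ik}=\sum_{j=0}^{m-1}\af^j(y_{i-j,k-j})
$$
then makes $\Delta(x)$ small at every trace in the orbit. By Kaplansky's theorem again, we may take $x$ from a fixed dense sequence $(x^{(l)})$ of tuples in $A$. Thus the periodic points split into invariant Borel sets $B_l$ such that $\sigma(\Delta(x^{(l)}))<\eta$ for $\sigma\in B_l$. The tuple $\sum_l1_{B_l}x^{(l)}$ has error at most $\eta$ on the periodic part.

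Let $z_\infty$ be the central projection corresponding to the aperiodic points, and let $L>1/\eta$. By the Rokhlin lemma for non-singular transformations, there is a central projection $z\le z_\infty$ such that $z,\dots,\af^{L-1}(z)$ are orthogonal and $z'=z_\infty-\sum_{j=0}^{L-1}\af^j(z)$ satisfies $\tau(\af^j(z'))<\eta$ for $0\le j<L$. After replacing $z$ by the floor of least trace, we have $\tau(z+z')<2\eta$. Since $A$ is $\cZ$-stable, $N$ contains a unital system of matrix units $(y_{ik})$ which commutes with $\bigcup_{0\le j<L}\af^{-j}(\cF)$ as nearly as we wish in the $2$-norm. Put
$$
x_{ik}=\sum_{j=0}^{L-1}\af^j(zy_{i-j,k-j}).
$$
The commutators with $\cF$ are as small as we wish. On $z_\infty$, the other terms of $\Delta(x)$ are supported under $z+z'$ and are bounded by a constant depending only on $n$. This proves the claim.

Let $\ep>0$. By the claim and the Hahn--Banach theorem, some convex combination of the affine functions $\tau\mapsto\tau(\Delta(x))$ is less than $\ep$ on all of $T(A)$. Taking rational coefficients and allowing repetitions, we get tuples $x^{(1)},\dots,x^{(k)}$ in $A$ with
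$$
\frac1k\sum_{l=1}^k\tau(\Delta(x^{(l)}))<\ep\qquad(\tau\in T(A)).
$$
Let $z_1,\dots,z_k\in\bar F^\af$ be the diagonal matrix units of the copy of $M_k$ in Theorem \ref{TMcD}. Then $\tau(z_la)=\tau(a)/k$ for $a\in A$ and every limit trace $\tau$. By (\ref{eglue}), the tuple $x=\sum_lz_lx^{(l)}$ in $A^\omega$ satisfies $\tau(\Delta(x))<\ep$ for every limit trace. The $\ep$-test completes the proof.
\end{proof}

\begin{thm}\label{MT2}
Let $A$ be a unital separable simple nuclear approximately divisible $C^*$-algebra with $T(A)\ne\emptyset$. For $\af\in\Aut(A)$, the following are equivalent:

{\rm (1)} $\af$ is strongly outer;

{\rm (2)} $\af$ has the tracial Rokhlin property;

{\rm (3)} $\af$ has the Rokhlin property.
\end{thm}

\begin{proof}
(1) $\Rightarrow$ (2). Fix $n\ge2$ and take $(x_{ij})$ as in Lemma \ref{Lunif}. Lift the $x_{jj}$ to mutually orthogonal positive contractions $b_0,\dots,b_{n-1}\in F$. The differences $\af^{-j}(b_j)-b_0$ lie in $J$. Let $c\in J$ be a positive contraction which acts as a unit on them, and put $b=b_0(1-c)b_0$. Then
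$$
b=\af^{-j}(b_j)(1-c)\af^{-j}(b_j)\qquad(0\le j<n).
$$
So $\af^j(b)\in b_jFb_j$, and $b,\af(b),\dots,\af^{n-1}(b)$ are mutually orthogonal. By Theorem \ref{Tcomp}, every $\sigma\in T(F)$ vanishes on $J$. Since $b$ lifts $x_{00}$, we have $d_\sigma(b)\ge\sigma(b)=1/n$.

Let $k\ge1$ and take a unital homomorphism $M_{nk+1}\oplus M_{nk+2}\to F$. Let $g$ be the image of a projection of rank $k$ in each summand. Then
$$
\frac{k}{nk+2}\le\sigma(g)<\frac1n\qquad(\sigma\in T(F)).
$$
By Theorem \ref{Tcomp}, $g$ is equivalent to a projection $e\in\overline{bFb}$. This $e$ is a tower of height $n$. As $\sigma\circ\af^j$ is again a trace on $F$,
$$
\sigma\Big(1-\sum_{j=0}^{n-1}\af^j(e)\Big)\le\frac{2}{nk+2}\qquad(\sigma\in T(F)).
$$
Represent the floors by orthogonal projections in $A$, and apply this inequality to the limit traces. We obtain approximately central towers in $A$ whose remainder has trace less than $3/(nk+2)$ at every point of $T(A)$. Since $k$ is arbitrary and $A$ has strict comparison \cite{R}, (2) follows.

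(2) $\Rightarrow$ (3) is Theorem \ref{MT1}.

(3) $\Rightarrow$ (1). Suppose that $k>0$, that $\tau\circ\af^k=\tau$, and that $\af^k$ is inner on $\pi_\tau(A)''$. Let $\tau_\omega$ be the limit trace given by the constant sequence $\tau$. Then $\|\af^{\pm k}(x)-x\|_{2,\tau_\omega}=0$ for all $x\in F$. Apply Definition \ref{Drok} with $n=2k$. Each floor $x$ is orthogonal to $\af^k(x)$ or to $\af^{-k}(x)$, so $\tau_\omega(x)=0$. This is impossible, since the floors add up to $1$.
\end{proof}

The next lemma is well known; compare \cite{P,HWZ}.

\begin{Lem}\label{Ldense}
Suppose that $A$ is $\cZ$-stable and $T(A)\ne\emptyset$. Then every $\af\in\Aut(A)$ is approximately unitarily equivalent to a strongly outer automorphism.
\end{Lem}

\begin{proof}
Let $\bt$ be the shift on $\cZ\cong\bigotimes_{\Z}\cZ$. Take a non-scalar $x\in\cZ$, and let $x_m$ be its copy in the $m$-th factor. The sequence $(1\otimes x_m)$ is central in $A\otimes\cZ$. For $k\ne0$ and any trace $\tau$, the number $\|1\otimes(\bt^k(x_m)-x_m)\|_{2,\tau}$ is positive and independent of $m$. Hence $\af\otimes\bt$ is strongly outer. There is an isomorphism $\phi:A\to A\otimes\cZ$ which is approximately unitarily equivalent to $a\mapsto a\otimes1$ \cite[Theorem 2.2]{TW1}. Then $\phi^{-1}\circ(\af\otimes\bt)\circ\phi$ is approximately unitarily equivalent to $\af$.
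\end{proof}

\begin{thm}\label{MT3}
Let $A$ be a unital separable simple nuclear $\cZ$-stable $C^*$-algebra with $T(A)\ne\emptyset$. The following are equivalent:

{\rm (1)} $A$ is approximately divisible;

{\rm (2)} every strongly outer automorphism of $A$ has the Rokhlin property;

{\rm (3)} some automorphism which fixes every trace has the Rokhlin property.

\noindent
In this case, the automorphisms with the Rokhlin property form a dense $G_\dt$ subset of $\Aut(A)$, and also of each approximate unitary equivalence class.
\end{thm}

\begin{proof}
Theorem \ref{MT2} gives (1) $\Rightarrow$ (2). Lemma \ref{Ldense}, applied to $\id_A$, gives (2) $\Rightarrow$ (3).

Let $\af$ be as in (3). If $\tau$ is a limit trace and $x\in F_+$, then $a\mapsto\tau(ax)$ is a bounded trace on $A$, and so it is $\af$-invariant. Since $\tau\circ\af=\tau$, we get $\tau(a\af(x))=\tau(\af^{-1}(a)x)=\tau(ax)$. By Theorem \ref{Tcomp}, every $\sigma\in T(F)$ is $\af$-invariant. Take $e,f$ as in Definition \ref{Drok} with $n=9$, and put $x=\sum_{j=0}^3\af^j(e+f)$. Then
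$$
2/5\le\sigma(x)\le4/9\qquad(\sigma\in T(F)).
$$
By Theorem \ref{Tcomp}, $x$ is equivalent in $F$ to a projection $x'\le1-x$. Since $\sigma(1-x-x')\le1/5$, the projection $1-x-x'$ is equivalent to a subprojection of $x$. The two partial isometries generate a unital image of $M_2\oplus M_3$ in $F$. So (1) holds.

The existence of towers in $A$ with a given height, finite set and tolerance is an open condition on $\af$. So the Rokhlin property defines a $G_\dt$ set. It is unchanged by inner perturbations, and density follows from Lemma \ref{Ldense}.
\end{proof}

We return to the problem of Lin and Osaka. Their theorem concerns the case in which $A$ is an $A\T$-algebra and $\gamma_0=\id$ below.

\begin{Cor}\label{Creal}
Let $A$ be a unital simple infinite dimensional AH-algebra with slow dimension growth and real rank zero. Let $(\gamma_0,\gamma_1)$ be any automorphism of $(K_0(A),K_0(A)_+,[1_A],K_1(A))$.

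{\rm (1)} There is a strongly outer $\af\in\Aut(A)$ with $\af_{*0}=\gamma_0$ and $\af_{*1}=\gamma_1$.

{\rm (2)} Every such $\af$ has the tracial Rokhlin property and the Rokhlin property. The crossed product $A\rtimes_\af\Z$ is a simple AH-algebra of real rank zero.

{\rm (3)} Suppose that a positive power of $\gamma_0$ is the identity on a subgroup $G$ with $\rho_A(G)$ dense in $\rho_A(K_0(A))$. Then every such $\af$ has the tracial cyclic Rokhlin property and the cyclic Rokhlin property.
\end{Cor}

\begin{proof}
By classification \cite{EG}, some automorphism induces $(\gamma_0,\gamma_1)$. So (1) follows from Lemma \ref{Ldense}. The first part of (2) is Theorem \ref{MT2}. The crossed product is simple, stably finite and of real rank zero by \cite{OP}. It has finite nuclear dimension by \cite[Theorem 4.1]{HWZ}, and it satisfies the UCT. By \cite[Corollary D]{TWW} and the description of the range of the invariant in \cite{EG}, it is an AH-algebra. Part (3) follows from (2) and Theorems \ref{TLin} and \ref{MT1}.
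\end{proof}

In the following case, the condition in (3) is also necessary.

\begin{Cor}\label{Ccyc}
Let $A$ be a unital simple infinite dimensional $A\T$-algebra of real rank zero with a unique trace $\tau$. Suppose that $K_0(A)$ has finite rank. For $\af\in\Aut(A)$, the following are equivalent:

{\rm (1)} $\af$ is strongly outer, and $\{\tau(g):g\in K_0(A),\ \af_{*0}(g)=g\}$ is dense in $\R$;

{\rm (2)} $\af$ has the tracial cyclic Rokhlin property;

{\rm (3)} $\af$ has the cyclic Rokhlin property.
\end{Cor}

\begin{proof}
The implications (1) $\Rightarrow$ (2) $\Rightarrow$ (3) follow from Corollary \ref{Creal} and Theorem \ref{MT1}. Assume (3). Then $\af$ is strongly outer by Theorem \ref{MT2}. Since $K_0(A)$ is torsion free and of finite rank, its $\af_{*0}$-periodic elements have a common period $k$. A nonzero cyclic tower of height $n$ or $n+1$ gives a periodic element $g$ with $0<\tau(g)\le1/n$. Then $\sum_{j=0}^{k-1}\af_{*0}^j(g)$ is fixed, and its trace lies in $(0,k/n]$. As $n$ is arbitrary, (1) follows.
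\end{proof}

\begin{Remark}
Theorem \ref{TMcD} enters only through Lemma \ref{Lunif}. For the automorphisms $\af\otimes\bt$ of Lemma \ref{Ldense}, that lemma follows directly from Connes' theorem applied to $\bt$. So Theorem \ref{MT1}, the genericity statement, and the existence of automorphisms with the Rokhlin property and prescribed $K$-theory do not depend on \cite{OAI,G1,G2}.

We do not obtain a criterion for the cyclic Rokhlin property when the $K$-theory and the traces are arbitrary. Nor do we decide which automorphisms have the Rokhlin property when $A$ is not approximately divisible and the traces are moved.
\end{Remark}

We close with two examples. The first shows that the theorem of Lin and Osaka does not extend to arbitrary $\gamma_0$ if one insists on cyclic towers.

\begin{Ex}\label{Excyc}
Let $\theta$ be irrational, and define $\rho:\Z^3\to\R$ by $\rho(a,b,c)=a+b\theta$. With positive cone $\{0\}\cup\{g:\rho(g)>0\}$ and order unit $(1,0,0)$, the group $\Z^3$ is $K_0(A)$ for a unital simple AF-algebra $A$ with a unique trace. Put $\gamma_0(a,b,c)=(a,b,b+c)$. The elements fixed by $\gamma_0$ have integer trace. By Corollary \ref{Creal}, $\gamma_0$ is induced by an automorphism with the Rokhlin property. By Corollary \ref{Ccyc}, no automorphism which induces $\gamma_0$ has the tracial cyclic Rokhlin property.
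\end{Ex}

The second shows that Theorem \ref{MT1} fails without nuclearity. The algebra is of the type introduced by Dadarlat \cite{Da}, and the spectral gap argument is in the spirit of Niu and Wang \cite{NW}.

\begin{Ex}\label{Exnonnuc}
Let $\Gamma$ be the free group on $g_1,g_2$. Let $C$ be its full group $C^*$-algebra, and $\tau_\Gamma$ the canonical trace. Since $C$ is residually finite dimensional, there are unital representations $\pi_n:C\to M_{d_n}$ such that every tail of the sequence $(\pi_n)$ is separating. Put $l_n=1+d_nn!$, $k_1=1$, $k_{n+1}=k_nl_n$ and $A_n=M_{k_n}\otimes C$. Map $A_n$ into $A_{n+1}$ by $\id\otimes\psi_n$, where
$$
\psi_n:C\to M_{l_n}\otimes C,\qquad\psi_n(c)=c\oplus(\pi_n(c)\otimes1_{n!})1_C.
$$
The limit $A$ is unital and simple. Every nonzero positive element of $A$ Cuntz dominates a nonzero projection of some $M_{k_m}\otimes1_C$.

Let $v_n\in M_{n!}$ be the cyclic shift, and put $u_n=1_{k_n}\otimes(1\oplus(1_{d_n}\otimes v_n))\in A_{n+1}$. Then $u_n$ commutes with $A_n$, so $\af=\lim_n\Ad(u_1\cdots u_n)$ is an automorphism of $A$. The diagonal matrix units of $M_{n!}$ give projections in $A_{n+1}$ which commute with $A_n$ and are cyclically permuted by $\af$. The remainder is a scalar projection of normalized rank $1/l_n\to0$. Grouping the floors modulo a given divisor of $n!$, we see that $\af$ has the tracial cyclic Rokhlin property.

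The formula $\varphi(x)=\tau_\Gamma(x_{11})$, $x\in A_n$, defines an $\af$-invariant state on $A$. The image in $A_n$ of $g\in\Gamma\subset A_1$ has the form $g\oplus\rho_n(g)1_C$, where $\rho_n$ is a finite dimensional unitary representation. For $x\in A_n$, regard its first column $(x_{11},\xi)$ as a vector in $\ell^2(\Gamma)\oplus(\C^{k_n-1}\otimes\ell^2(\Gamma))$. The group acts on this space by
$$
(x_{11},\xi)\mapsto(gx_{11}g^{-1},\rho_n(g)\xi g^{-1}),
$$
and $g_i$ moves the column by at most $\|[x,g_i]\|$. The representation on the second summand is a multiple of the regular one. The conjugation representation on $\ell^2(\Gamma\setminus\{1\})$ has no almost invariant vectors. So there is a constant $\kappa$, independent of $n$, such that
$$
\varphi\big((x-\varphi(x))^*(x-\varphi(x))\big)\le\kappa\max_i\|[x,g_i]\|^2.
$$
By density, this holds for all $x\in A$. Hence $\varphi$ induces an $\af$-invariant state on $F$ which takes only the values $0$ and $1$ on projections. Such a state vanishes on every floor of a tower of height at least $2$. Therefore $\af$ does not have the Rokhlin property.
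\end{Ex}

\end{document}
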